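\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\Exp}{\operatorname{Exp}}

\title{Universality of the critical directed landscape in half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study half-space last passage percolation with exponential weights in the bulk and a general weight law on the boundary. For every boundary law in a fixed neighborhood of the exponential law, we prove that there is a critical boundary strength, and that throughout its critical window the model converges to the half-space directed landscape. In particular, the fluctuations at criticality are GOE Tracy--Widom, and the excess time constant vanishes quadratically, as predicted by Kardar.

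The boundary law does not change with the size of the system, and it may be bounded, discrete or singular. No exact formula, stationary measure or expression for the critical point is known for these models.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Planar random metrics in the Kardar--Parisi--Zhang (KPZ) class are believed to share one scaling limit, the directed landscape of \cite{DOV}. Convergence has been proved for a range of exactly solvable models, among them exponential last passage percolation (LPP) \cite{DV}.

A boundary adds a phase transition. Kardar \cite{Ka} predicted that a path in a random half-plane attaches to an attractive wall only beyond a critical attraction, and that the excess free energy then grows quadratically. For solvable LPP, Baik and Rains \cite{BR} found the fluctuations across this transition, with the GOE Tracy--Widom law at the critical point. See \cite{BBCS} for exponential weights and \cite{IMS,He} for positive temperature. Building on the formulas of \cite{Zh}, Dauvergne and Zhang \cite{DZ26} constructed the full scaling limit in the critical window. This is the half-space directed landscape $\cL^\rho$, which they expect to be universal. Chen \cite{Ch} has since obtained it from polynuclear growth.

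In these works the boundary weights are matched to the bulk weights, exponential with exponential and so on. The matching supplies exact formulas, explicit stationary measures \cite{BC}, and the location of the critical point. All three are lost when the boundary law is changed, however slightly. Nor is a slight change a small perturbation. A critical geodesic of length $n$ collects about $n^{2/3}$ boundary weights, while its passage time fluctuates by only $n^{1/3}$. Universality therefore requires an almost exact cancellation at an unknown value of the parameter.

In this paper we prove that this cancellation occurs for all boundary laws near the solvable one. We know of no earlier critical limit theorem for a half-space KPZ model whose stationary measure and critical point are not explicit.

\subsection{Convergence in the critical window}

Let $\mu$ be a probability measure on $[0,\infty)$, and define the tilted laws
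\[
\mu_a(dx)\propto e^{-(a-1/2)x}\mu(dx).
\]
They decrease stochastically in $a$. If $\mu=\Exp(1/2)$, then $\mu_a=\Exp(a)$. Put independent weights on $\{(i,j)\in\Z^2:i\ge j\}$, with law $\Exp(1)$ for $i>j$ and $\mu_a$ for $i=j$. Let $G(u;v)$ be the largest weight of an up-right path from $u$ to $v$. As in \cite{DZ26}, set $(x,s)_n=(\lfloor ns+2^{5/3}n^{2/3}x\rfloor,\lfloor ns\rfloor)$ and, for $x,y\ge0$ and $s<t$,
\[
\cL_n(x,s;y,t)=2^{-4/3}n^{-1/3}\big(G((x,s)_n;(y,t)_n)-4n(t-s)-2^{8/3}n^{2/3}(y-x)\big).
\]

\begin{theorem}\label{T:main}
For every $\vartheta\in(0,1/8]$ there is $\epsilon_0>0$ with the following property. Suppose that $\int e^{\vartheta x}\mu(dx)\le2$, and that $\mu$ is within L\'evy distance $\epsilon_0$ of $\Exp(1/2)$. Then there are constants $a_c=a_c(\mu)$ and $\sigma=\sigma(\mu)>0$ such that, for every $\rho\in\R$, if
\[
a=a_c-2^{-4/3}\sigma\rho\,n^{-1/3},
\]
then $\cL_n$ converges in distribution to $\cL^\rho$, uniformly on compact sets.
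\end{theorem}

The value $a_c$ is the depinning point. Let $g(a)=\lim_n G(1,1;n,n)/n$.

\begin{theorem}\label{T:kardar}
Under the same assumptions, $g(a)=4$ for $a\ge a_c$, and
\[
g(a)-4\sim16\,\sigma^{-2}(a_c-a)^2\qquad\text{as }a\uparrow a_c.
\]
At $a=a_c$, the variable $2^{-4/3}n^{-1/3}(G(1,1;n,n)-4n)$ converges to the GOE Tracy--Widom law.
\end{theorem}

\begin{remark}[Examples]
The theorems cover Gamma laws with shape near $1$, exponential weights truncated at a large level, and exponential weights rounded to a fine lattice. They also cover a wall on which a small fixed fraction of the weights is drawn from an arbitrary law with an exponential moment. In particle language, the model is TASEP on the half-line with a reservoir that refills the first site after a waiting time of law $\mu_a$.
\end{remark}

\begin{remark}[Scope]
We do not treat boundary laws far from the exponential law, such as constant weights, and $\epsilon_0$ is not explicit. See Section \ref{S:open}. For pinning without bulk disorder, results on the irrelevance of weak boundary disorder are known \cite{Al}. They rest on a renewal structure which is absent here.
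\end{remark}

\subsection{Ingredients: exchange, compactness and reflection}

We replace the boundary weights by $\Exp(\alpha)$ weights one at a time, starting from the last. The profile coming from the future is then a random walk. One exchange costs $\E\psi(Z)$, where $\psi$ is an explicit function and $Z$ is the amount by which paths through the exchanged site fall short of the optimum. At spatial scale $\ell$ there are $\ell^{3/2}$ exchanges, and fluctuations have size $\ell^{1/2}$. So we need $\E\psi(Z)=o(\ell^{-1})$, whereas $\E|\psi(Z)|$ is about $\ell^{-1/2}$.

Our main estimate says that one linear condition on $\psi$ improves the bound to $O(\ell^{-1.3})$, uniformly in the initial data, as long as the model stays close to $\cL^0$. The parameter $a$ is used to meet that condition. The exchange then shows that the model is close to $\cL^0$ at the next scale, which closes an induction.

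To prove the estimate we divide $\E\psi(Z)$ by its own size and pass to a limit. Coalescence of geodesics gives compactness. In the limit, the gap between the optimum and the boundary is carried across scales by a reflected Brownian motion. Its transition density is even, and this removes the one correction that would have had order $\ell^{-1}$.

Exchanging against a stationary profile, and reaching point data by absolute continuity, are ideas of \cite{DZ24,DZ26}. The use of two coupled stationary profiles comes from \cite{BBS20,BBS21}, and testing coalescence at several times from \cite{BGH}. The compactness scheme is modeled on the stability of spectra of transfer operators \cite{KL} and on blow-up proofs of elliptic estimates \cite{Si}. The critical point is found by nested intervals, as in \cite{BS}.

\subsection*{Organization of the remaining text}
Section \ref{S:prelim} collects estimates for LPP, and Section \ref{S:coal} proves a coalescence bound in $\cL^0$. The main estimate is stated in Section \ref{S:cost} and proved in Section \ref{S:blowup}. Section \ref{S:tuning} deduces the theorems.

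\subsection*{Notation and conventions}
A \emph{profile} is a function from $\Z_{\ge0}$ or $\R_{\ge0}$ to $[-\infty,\infty)$. We write $\diamond$ for max-plus composition, so that $(f\diamond X)(z)=\sup_x(f(x)+X(x,z))$. Constants $C,c$ may depend on $\vartheta$. A quantity is \emph{negligible} in a small parameter $r$ if it is $O(r^q)$ for every $q$.

A \emph{scale} is a number $\ell\in\{16,64,256,\dots\}$. In \emph{units of $\ell$} we divide distances by $\ell$, times by $\ell^{3/2}$ and weights by $\ell^{1/2}$. We ignore rounding. Brownian motions have the diffusivity of the walks that they approximate. Every boundary law $\nu$ below satisfies $\int e^{\vartheta x/2}\nu(dx)\le3$, which holds for $\mu_a$ when $|a-1/2|\le\vartheta/2$.

\section{Estimates for last passage percolation}\label{S:prelim}

This section records tail bounds for general boundary laws and three facts about the solvable model.

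\subsection{Column transfer and stationarity}

Let $\omega_t(i)$ be the weight at $(t,t-i)$. We call $t$ the time and $i$ the depth. For $x,z\ge0$ put
\[
X(x,t-1;z,t)=\sum_{i=z}^{x+1}(\omega_t(i)-2)\quad\text{if }z\le x+1,
\]
and $-\infty$ otherwise. Let $X_{s,t}=X(\cdot,s;\cdot,t)$ be the composition of these kernels. Thus $X(x,s;z,t)$ is $G(s+1,s-x;t,t-z)$ with $2$ subtracted at each vertex. Write $X^\ell$ for $X$ in units of $\ell$, interpolated continuously. Convergence of $X^\ell$ is equivalent to convergence of $\cL_n$ with $n\asymp\ell^{3/2}$, up to a linear change of units that we suppress.

The \emph{exact model} with parameter $\alpha$ has boundary law $\Exp(\alpha)$. We use two results of \cite{DZ26}.
\begin{itemize}[nosep]
\item The exact model with $\alpha=1/2-2^{-4/3}\rho n^{-1/3}$ converges to $\cL^\rho$ (Theorem 1.1 there). By monotonicity and continuity in $\rho$, one may take $\rho_n\to\rho$.
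\item Let $\mathcal M$ be a random continuous function with the reverse triangle inequality and independent time increments. If $f\diamond\mathcal M_{s,t}$ and $f\diamond\cL^\rho_{s,t}$ have the same law for all $s<t$ and all finitely supported $f$, then $\mathcal M$ has the law of $\cL^\rho$ (Theorem 1.15 there).
\end{itemize}

The next lemma is the Burke property \cite{BCS,BC}. Additive constants of profiles are distributed according to Lebesgue measure.

\begin{lemma}\label{L:burke}
In the exact model, the walk with increments $2-\Exp(\alpha)$ is stationary for $f\mapsto f\diamond X_{s,t}$. The walk with increments $\Exp(1-\alpha)-2$ is stationary for $S'\mapsto S=X_{s,t}\diamond S'$. Given $S$, the profile $-S'$ is distributed as the forward evolution of $-S$ in the exact model with parameter $1-\alpha$. Here $S$ is first extended by an independent step to depth $-1$, which serves as the boundary.

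In the limit, Brownian motion $f$ is stationary for $\cL^0$. Given $h=f\diamond\cL^0_{s,t}$, the profile $-f$ has the law of $\cL'_{s,t}\diamond(-h)$ for an independent copy $\cL'$ of $\cL^0$.
\end{lemma}

\subsection{Tail bounds}

By \cite[Theorem 1.12]{DZ26} we can fix $C_0$ such that $\P(X^\ell(0,0;0,1)\ge C_0)\le1/8$ in the exact model whenever $|\alpha-1/2|\le\ell^{-1/2}$. Call a boundary law \emph{tame up to $L$} if this probability is at most $1/4$ at every scale $\ell\le L$.

\begin{lemma}\label{L:tails}
Suppose the boundary law is tame up to $\ell$. There is a variable $\Theta$, whose moments are bounded in terms of $\vartheta$ alone, such that in units of $\ell$, for all $x,z\ge0$ and $0\le s\le t\le1$,
\begin{equation}\label{E:box}
X(x,s;z,t)\le\Theta\log(2+x)-2|x-z|,\qquad X(x,s;x,t)\ge-\Theta\log(2+x).
\end{equation}
Moreover, for any sequence of such laws with $\ell\to\infty$, the functions $X^\ell$ are tight.
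\end{lemma}

\begin{proof}
Let $X^0$ be the model with zero boundary weights. For $X^0$, the one-point bounds \cite[Theorems 3.4 and 3.13]{DZ26} give \eqref{E:box} with a variable $\Theta^0$, by the usual chaining and a union bound over unit boxes (see \cite[Theorem 4.2]{BGZ}).

Since $X\ge X^0$, it remains to bound the gain $\Gamma[s,t]=\sup(X-X^0)$, where the supremum is over endpoints with times in $[s,t]$. Cut a geodesic at its first and last boundary visits, and extend the middle piece to $(0,0)$ and $(0,1)$. This gives
\begin{equation}\label{E:gain}
\Gamma[0,1]\le X(0,0;0,1)+3\Theta^0 .
\end{equation}
Hence $\P(\Gamma[0,1]>C)\le1/2$. The gain is subadditive in the time interval, and one column contributes at most its boundary weight. Restart it each time it exceeds $C$. Then $\Gamma[0,1]\le N(C+\max_t\omega_t(0))$, where $N$ has geometric tails. This bounds all moments of $\Gamma[0,1]$.

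The same bound at smaller scales shows that the largest gain over a time interval of length $\theta$ in a compact set tends to zero in probability as $\ell\to\infty$ and then $\theta\to0$. So we may replace $X$ by $X^0$ near both endpoints. Tightness then follows from that of $X^0$ \cite[Theorem 4.1]{DZ26}, with \eqref{E:box} confining the intermediate points.
\end{proof}

We also use a standard consequence of these bounds. For a short time $\tau$, geodesics in a bounded region move by at most $\tau^{2/3-c}$, outside an event that is negligible in $\tau$. Up to such events, passage times in separated regions of a thin time slab are independent. Away from the boundary they agree with full-space passage times. Both facts pass to the limit.

\subsection{Comparison with stationary profiles}

A \emph{queueing pair} with parameter $\lambda\ge1$ consists of the centered service and departure walks $R^-,R^+$ of a stationary $M/M/1$ queue, or their Brownian limits, with drifts of order $-\lambda$ and $\lambda$ in the units in use. The difference $R^+-R^-$ is nondecreasing. For every interval $I$, Burke's theorem gives the following.
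\begin{enumerate}[nosep,label=(Q\arabic*)]
\item The increments of $R^+$ to the left of $I$, of the pair on $I$, and of $R^-$ to the right of $I$ are independent.
\item The probability that $R^+-R^-$ is not constant on $I$ is at most $C\lambda|I|^{1/2}$.
\end{enumerate}
We will also use that a walk with drift $O(\lambda)$ stays below $w$ over a distance $d$ with probability at most $Cw(\lambda+d^{-1/2})$, provided $w$ is at least the size of one step.

\begin{lemma}\label{L:sandwich}
Take the exact model with $|\alpha-1/2|\le\ell^{-1/2}$, in units of $\ell$. Let $t-s$ be of order one and $C\le\lambda\le\ell^{0.01}$. There is a queueing pair, built from the weights in $[s,t]$ and independent randomness, with the following property. With probability at least $1-Ce^{-c\lambda}$, for every $z\le\lambda$, the increments of $X(\cdot,s;z,t)$ on $[0,\lambda]$ lie between those of $R^-$ and $R^+$.

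The same holds in either spatial variable for $\cL^0$ and for full-space exponential LPP.
\end{lemma}

\begin{proof}
Reflect the lattice in an antidiagonal, and run the two-sided stationary initial condition of \cite[Section 3.3]{DZ26} with slope parameter $\beta=C\lambda\ell^{-1/2}$. By Lemmas 3.17 and 3.19 there, our increments lie between those of the two halves of the evolved profile. These halves are the service and departure walks of a queue with initial sojourn time $\Exp(\beta+\alpha-1/2)$. Lowering this time to the stationary $\Exp(2\beta)$ only increases the departure increments. The statement for $\cL^0$ follows by taking a limit and by time reversal. For full space, see \cite{BBS20,BBS21}.
\end{proof}

The next lemma says that a smooth change of a stationary profile has little effect near the boundary at later stages of the evolution.

\begin{lemma}\label{L:influence}
In the setting of Lemma \ref{L:sandwich}, let $S=X_{s,t}\diamond S'$ with $S'$ stationary. Let $\Phi$ be a bounded function of the increments on a compact interval, Lipschitz in the uniform norm. Put
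\[
\Phi_*=\E[\Phi(S')\mid S],\qquad\Phi_v=\E\big[\Phi_*\bigm|S|_{[v,\infty)}\big].
\]
For $\varsigma>0$ and $\ell^{-1}\le v\le1$ there is an increasing function $q_v$ of the increments of $S$ on $[v,1]$, with $\E q_v\le Cv^{1-\varsigma}$, such that $|\Phi_*-\Phi_v|\le q_v$ outside an event that is negligible in $v$.

The same holds for the forward evolution under $\cL^0$. If $\Phi$ also depends on the additive constant and has bounded support, the bound holds for the integral of $|\Phi_*-\Phi_v|$ over that constant.
\end{lemma}

\begin{proof}
Let $\lambda=C\log^2(2/v)$ and $w=\lambda v^{1/2}$. Resample $S$ on $[0,v]$, keeping it fixed on $[v,\infty)$. Generate $S'$ from both versions with the same weights, as in Lemma \ref{L:burke}. Outside a negligible event, both versions oscillate by at most $w$ on $[0,v]$, so the two outputs differ by at most $2w$.

The outputs agree on the compact interval unless some geodesic starts in $[0,v]$. By Lemma \ref{L:sandwich}, this forces $R^--S$ to stay below its value at $v$ plus $Cw$ on $[v,1]$. The conditional probability of this event given $S$ is increasing in the increments of $S$, and has mean at most $C\lambda w$. Let $q_v$ be $Cw$ times this probability, plus a negligible constant. For the last claim, note that given the weights and the increments, only a set of additive constants of bounded measure contributes.
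\end{proof}

\section{Coalescence near the boundary}\label{S:coal}

Geodesics ending within distance $b$ of the boundary may fail to coalesce. We need the probability of this failure, jointly with the event that the boundary is nearly optimal, to be much smaller than $b$.

\begin{prop}\label{P:coal}
There is a finite set $\mathcal S\subset(0,1/2)$ with the following property. Let $f\not\equiv-\infty$ be upper semicontinuous with $f(x)\le C(1+x^{3/4})$. Let $h=f\diamond\cL^0_{0,t}$ with $t\in[3/4,1]$, and let $S$ be an independent Brownian motion. Let $\mathcal C_b$ be the event that, at some time in $\mathcal S$, all geodesics from $f$ to $[0,b]\times\{t\}$ pass through one point off the boundary. Then, with a constant depending on $f$,
\[
\P\Big(\mathcal C_b^c\cap\Big\{\max_{[0,1]}(h+S)\le(h+S)(0)+b^{1/2}\Big\}\Big)\le Cb^{1.45}.
\]
\end{prop}

We start with a count. Take two independent queueing pairs $R^\pm,\tilde R^\pm$ with parameter $\lambda$ on an interval $J$ of length at most $\lambda$. Call $I=[i\epsilon,(i+2)\epsilon]\cap J$ \emph{exceptional} if
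\begin{itemize}[nosep]
\item one of $R^+-R^-$ and $\tilde R^+-\tilde R^-$ is not constant on $I$, and
\item some function with increments between those of $R^-+\tilde R^-$ and $R^++\tilde R^+$ attains its maximum over $J$ in $I$.
\end{itemize}

\begin{lemma}\label{L:count}
The probability that some interval is exceptional is at most $C\lambda^C\epsilon^{0.45}$.
\end{lemma}

\begin{proof}
Outside a negligible event, all four walks oscillate by at most $w=\lambda\epsilon^{0.49}$ on every $I$. The second condition then has two consequences. The process $R^-+\tilde R^-$, read rightwards from $I$, stays below $Cw$. So does $-(R^++\tilde R^+)$, read leftwards from $I$. By (Q1) these two events and the first condition are independent. If $d_\pm$ are the distances from $I$ to the ends of $J$, the three events have joint probability at most
\[
C\lambda^C\epsilon^{1/2}\epsilon^{0.98}(\epsilon+d_-)^{-1/2}(\epsilon+d_+)^{-1/2}.
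\]
Now sum over $I$.
\end{proof}

Given profiles $f,f'$, call a geodesic $\gamma$ from time $0$ to time $1/2$ \emph{$w$-optimal} if its length plus $f(\gamma(0))+f'(\gamma(1/2))$ is within $w$ of $f\diamond\cL^0_{0,1/2}\diamond f'$.

\begin{lemma}\label{L:ties}
There is a finite set $\mathcal S\subset(0,1/2)$ with the following property. For all $f,f'$ supported in $[0,\log^3(1/w)]$, with probability at least $1-Cw^{0.99}$, there is a time in $\mathcal S$ at which all $w$-optimal geodesics pass through one point off the boundary.
\end{lemma}

\begin{proof}
We first prove a density bound for the full-space landscape $\cL$. Let $V=\phi\diamond\cL_{0,1}\diamond\phi'$, where $\phi,\phi'$ are supported in $[0,\theta^{2/3}]$ and have maximum $0$. Here $\theta$ is a small constant. The variable $V$ is a limit of convex functions of independent exponential variables. Its distribution function $F$ is therefore log-concave, by Pr\'ekopa's theorem \cite{Pr}.

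For large negative $v$, the Tracy--Widom lower tail gives $F(v)\le e^{-c|v|^3}$. It also gives
\[
F(v)\ge\P\big(\cL(0,-\theta;0,1+\theta)\le3v\big)-2\sup_{0\le x\le\theta^{2/3}}\P\big(\cL(0,0;x,\theta)\le v\big)\ge e^{-C|v|^3}.
\]
The first inequality follows by extending the optimal path for $V$ at both ends. Hence, for all $v$ and all $w\le1$,
\begin{equation}\label{E:density}
F(v+w)-F(v)\le w\,F(v+w)\,|\log F(v-1)|\le Cw.
\end{equation}

Now let $\epsilon=w^\varsigma$, and let $\mathcal S$ consist of $k$ equally spaced times, at the centers of disjoint time slabs. Outside a negligible event, the geodesics in question stay below $2\log^3(1/w)$, and move by at most $\epsilon/10$ in any time $\epsilon^2$. Fix $s\in\mathcal S$.

Suppose two $w$-optimal geodesics are at distance at least $\epsilon$ at time $s$. Then the best values through two separated boxes in the slab $[s-\epsilon^2,s+\epsilon^2]$ differ by at most $w$. The right-hand box is away from the boundary. Condition on the landscape outside this thin slab. Up to a negligible event, the two values are independent and the right-hand one is computed in $\cL$. Split its endpoints into small intervals, and apply \eqref{E:density} after rescaling and shearing. A union bound shows that this case has probability at most $Cw\epsilon^{-C}$, where the exponent is absolute.

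Suppose instead that two geodesics crossing the slab of $s$ are at distinct points of one interval $I=[i\epsilon,(i+2)\epsilon]$ at time $s$. Apply Lemma \ref{L:sandwich} to the two halves of the slab. If both differences were constant on $I$, the two points would maximize the same Brownian motion on $I$, which has probability zero. So $I$ is exceptional. Similarly, a geodesic at the boundary at time $s$ forces $R^-+\tilde R^-$ to have a maximum at $0$, which has probability zero. By Lemma \ref{L:count}, these failures have probability at most $C\epsilon^{0.4}$. They are independent for the $k$ slabs.

The lemma thus fails with probability at most $C_k(w\epsilon^{-C}+\epsilon^{0.4k})$. Take $\varsigma$ small, and then $k$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:coal}]
Let $\lambda=\log^2(1/b)$. Take the pair $R^\pm$ from Lemma \ref{L:sandwich} for the slab $[1/2,t]$, in the forward variable. Outside a negligible event, the increments of $h$ on $[0,1]$ lie between those of $R^\pm$. Also, the first half of every geodesic ending in $[0,b]$ is $w$-optimal, with $w=\lambda b^{1/2}$, for the restrictions of $f$ and $f'=\cL^0(\cdot,1/2;0,t)$ to $[0,\lambda]$.

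If $R^+-R^-$ is constant on $[0,b]$, these halves are $0$-optimal. Then $\mathcal C_b$ holds almost surely, by Lemma \ref{L:ties} with $w\downarrow0$. Otherwise two events occur: $R^+-R^-$ is not constant on $[0,b]$, and $R^-+S$ stays below its value at $b$ plus $Cw$ on $[b,1]$. By (Q1) and (Q2), they have joint probability at most $C\lambda^Cb$. The landscape before time $1/2$ is independent of them and of $f'$. So Lemma \ref{L:ties} gives a further factor $Cw^{0.99}$.
\end{proof}

\section{The cost of exchanging one boundary weight}\label{S:cost}

In this section we state the main estimate. We also show that the part of the system far from the boundary can be replaced by a single number.

\subsection{The main estimate}

Fix a boundary law and a reference parameter $\alpha$. Let $\psi:[0,\infty]\to\R$ satisfy $\psi(\infty)=0$ and $\|\psi\|:=\sup_ze^{\vartheta z/2}|\psi(z)|<\infty$.

A \emph{datum} at scale $\ell$ is a triple $(f,y,S)$. Here $f$ is a profile with $\limsup f(x)/x\le0$, the \emph{threshold} $y$ lies in $[-\infty,\infty]$, and $S$ is a real function on $[\ell,\infty)$. We require that, for some $D\ge1$ and in units of $\ell$,
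\[
|S(z)-S(x)|\le D\,(z-x)^{0.49}z^{0.02}+(z-x)/4,\qquad1\le x\le z.
\]
The least such $D$ is denoted by $D_\ell(S)$.

Extend $S$ to $[0,\ell]$ with independent $\Exp(1-\alpha)-2$ increments. Let $h$ be the evolution of $f$ from time $-\ell^{3/2}$ to time $0$, with the last boundary weight $\omega_0(0)$ set to zero. Define
\[
Z=\big(y\vee\sup(h+S)\big)-(h+S)(0),\qquad\Lambda_\ell(f,y,S)=\E\psi(Z),
\]
with $Z=\infty$ if $f\equiv-\infty$. Restoring a last boundary weight $\omega$ raises $y\vee\sup(h+S)$ by $(\omega-Z)_+$.

Conditioning at a smaller scale $r\ell$ gives
\begin{equation}\label{E:tower}
\Lambda_\ell(f,y,S)=\E\,\Lambda_{r\ell}(f_r,y,S),
\end{equation}
where $f_r$ is the profile at time $-(r\ell)^{3/2}$. We always assume $|\alpha-1/2|\le\ell^{-1/2}/100$. Then
\begin{equation}\label{E:D}
D_{r\ell}(S)\le Cr^{0.01}D_\ell(S)+D',
\end{equation}
where $D'$ depends only on the random increments and has uniformly bounded moments. Set
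\[
m(\ell)=\sup_{f,y,S}\frac{|\Lambda_\ell(f,y,S)|}{D_\ell(S)^{200}},\qquad
M(\ell)=\ell^{-1.3}\max\Big(\|\psi\|,\ \max_{\ell'\le\ell}(\ell')^{1.3}m(\ell')\Big).
\]
Finally, we single out one test. Let $T_\ell=\E\Lambda_\ell(f,-\infty,S)$, where $f$ is a walk with increments $2-\Exp(1/2)$, and $S(x)=-x/4$ for $x\ge1$ in units of $\ell$. It is linear in $\psi$, and $|T_\ell|\le m(\ell)$.

\begin{definition}
A scale $\ell\ge1/\delta$ is \emph{$\delta$-good} if the boundary law is tame up to $\ell$, if $|\alpha-1/2|\le\delta\ell^{-1/2}$, and if the laws of $X^\ell$ and $\cL^0$ are within Prokhorov distance $\delta$. The distance is taken with respect to a fixed metric for uniform convergence on compact sets.
\end{definition}

\begin{prop}\label{P:main}
There is $C_*$ with the following property. For every $\eta>0$ there is $\delta>0$ such that, at every $\delta$-good scale and for every $\psi$,
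\[
m(\ell)\le C_*|T_\ell|+\tfrac12M(\ell),\qquad|2T_\ell-T_{\ell/4}|\le\eta M(\ell).
\]
\end{prop}

\subsection{Removing the far field}

Because of cancellation, $M(\ell)$ can be much smaller than $\E|\psi(Z)|$. An unlikely event therefore cannot simply be discarded. The next lemma gives errors that are small relative to $M(\ell)$.

Work in units of $\ell$, and let $K$ be large. Fix $f$, $y$ and the restriction of $S$ to $[K,\infty)$. Let $S$ have random increments on $[0,K]$. We first choose a depth $\xi$ that good paths avoid.

Put $x_i=iK^{1/2}$ for $1\le i\le K^{1/2}/2$. Let $S^\circ$ be $S$ with its increments on all intervals $[x_i,x_i+1]$ replaced by zero, and let
\[
F_i=\max_{x\le K}\big(f(x)-|x-x_i|\big)+S^\circ(x_i).
\]
Take the first $i$ with $|F_{i+1}-F_i|\ge K^{0.2}$, and let $\xi$ be the one of $x_i,x_{i+1}$ with the smaller value of $F$. If there is no such $i$, let $\xi=x_1$. Note that $\xi$ depends only on the increments of $f$ and $S^\circ$ on $[0,K]$.

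Let $f^\xi$ equal $f$ on $[0,\xi]$ and $-\infty$ beyond. Let $S^\xi$ equal $S$ on $[0,\xi]$ and have slope $-1/4$ beyond. Let $\bar h$ be an independent evolution of $f$ for unit time in the exact model with parameter $1/2$, and put
\[
Y=y\vee\sup_{[\xi+1,\infty)}(\bar h+S).
\]

\begin{lemma}\label{L:surgery}
Suppose the boundary law is tame up to $\ell$, and let $H=K^{0.1}$. The following hold for every $q$.
\begin{enumerate}[label=(\alph*)]
\item If $D_\ell(S)\le K^{0.02}$ and
\[
y\vee\sup_{x\ge1}\big(f(x)+S(x)-H\log(2+x)\big)\ge\sup_x\big(f(x)-x/2\big)+S(1)+K^{0.2},
\]
then $|\Lambda_\ell(f,y,S)|\le C_qK^{-q}M(\ell)$.
\item In the construction above, suppose the part of $S$ on $[K,\infty)$ satisfies the regularity bound with $D=K^{0.01}$. Then
\[
\big|\E\Lambda_\ell(f,y,S)-\E\Lambda_\ell(f^\xi,Y,S^\xi)\big|\le C_qK^{-q}M(\ell).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (b) first. Suppose $f$ is finite somewhere on $[0,K]$, since otherwise the argument below works with any $\xi$. The differences $F_{i+1}-F_i$ are independent, and each contains an increment of $S$ of order $K^{1/4}$. So the probability that there is no suitable $i$ is negligible in $1/K$. The same is true of the event $D_\ell(S)>K^{0.02}$. On these events we use $|\Lambda_\ell|\le M(\ell)D_\ell^{200}$. From now on we condition on $S|_{[1,\infty)}$, outside these events.

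Take two independent environments. The inner one has the given boundary law, and the outer one is exact with parameter $1/2$. Compute $Y$ in the outer environment. Let $\tilde Z$ be the gap for $(f^\xi,Y,S^\xi)$ in the inner environment. Let $Z$ be the gap for $(f,y,S)$ in the environment that uses inner weights at depths up to $\xi$ and outer weights beyond.

For $k\ge0$ consider the times $[-8^{-k},-8^{-k-1}]$ and the depths $[4^{-k-1},4^{-k}]$. At the smallest scale, extend both intervals to $0$. Let $A_k$ be the following event, stated in units of $4^{-k}\ell$: the bounds \eqref{E:box} hold during these times in all three environments with $\Theta=H^{1/2}(3/2)^k$, and $S$ oscillates by at most this amount on these depths. By Lemma \ref{L:tails}, $\P(A_k^c)$ is negligible in $H^{-1/2}(2/3)^k$.

Suppose $A_k$ is the first of these events to fail. Condition on all weights before time $-8^{-k-1}$ and on $S$ beyond $4^{-k-1}$. For $\tilde Z$, condition also on the whole outer environment. The conditional means of $\psi(Z)$ and $\psi(\tilde Z)$ are then values of $\Lambda$ at the next scale. Each is at most $4^{1.3(k+1)}M(\ell)D^{200}$, with $D$ evaluated at that scale. At the last step we use $\|\psi\|$ instead. By \eqref{E:D} and Cauchy--Schwarz, all failures together contribute $O(K^{-q})M(\ell)$.

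On $\bigcap_kA_k$ we sum the bounds over $k$. In all three environments, and for $-1\le s\le t\le0$, this gives
\begin{equation}\label{E:typical}
X(x,s;z,t)\le H\log(2+x)-|x-z|,\qquad X(x,-1;x,0)\ge-H\log(2+x).
\end{equation}
Also $|S(x)-S(z)|\le H+|x-z|/3$ whenever $x\le K$, and the same holds for $S^\xi$. Call the sum of $f$, the length and $S$ (or $S^\xi$) the \emph{value} of a path. The optimum in the original system is at least
\[
V_0=\sup_x\big(f(x)+S(x)-H\log(2+x)\big).
\]
A path that starts at $x$ and meets the strip of depths $[\xi,\xi+1]$ has value at most
\[
f(x)-|x-\xi|+S(\xi)+CH\log(K+x).
\]
For $x>K$ this is below $V_0-H$, because $|x-\xi|\ge x/2$. For $x\le K$, let $\xi'$ be the other point in the pair that defined $\xi$. The value is then at most
\[
\max_{x'\le K}\big(f(x')-|x'-\xi'|\big)+S(\xi')-K^{0.2}+CH\log K\le V_0-H.
\]

Paths that avoid the strip have the same values in the two systems. So the two optima agree. The two best values ending at depth $0$ either agree or are both at most $V_0-H$. Hence $Z=\tilde Z$, or both are at least $H\ell^{1/2}$ in lattice units. In the second case the error is at most $2\|\psi\|e^{-cH\ell^{1/2}}=O(K^{-q})M(\ell)$.

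For (a), use the same events in a single environment. By \eqref{E:typical}, the hypothesis forces $Z\ge H\ell^{1/2}$ in lattice units on $\bigcap_kA_k$.
\end{proof}

\section{Proof of the main estimate}\label{S:blowup}

We argue by compactness. Take a sequence of boundary laws, reference parameters and functions $\psi$, with scales $\ell_n$ that are $1/n$-good. Normalize $\psi$ so that $M(\ell_n)=1$, and work in units of $\ell_n$. For $r=4^{-j}$ write $\Lambda^n_r$ for $\Lambda_{r\ell_n}$ and $D_r$ for $D_{r\ell_n}$. Then
\begin{equation}\label{E:growth}
|\Lambda_r^n|\le r^{-1.3}D_r^{200}.
\end{equation}
For small $r$ we always put $b=r^{0.99}$, and apply Lemma \ref{L:surgery} at scale $r\ell_n$ with $K=b/r$. Its errors are then negligible in $r$. By \eqref{E:D}, its regularity hypotheses fail with negligible probability.

\subsection{Equicontinuity}

We say that data $(f_n,y_n,S_n)$ \emph{converge} to $(f,y,S)$ if the following hold:
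\begin{itemize}[nosep]
\item $f_n\to f\not\equiv-\infty$ locally in the hypograph topology, $y_n\to y$, and $S_n\to S$ locally uniformly;
\item for some $C$ and all $n$, we have $D(S_n)\le C$, $f_n(x)\le C(1+x^{3/4})$ and $S_n(x)\le C-x/C$.
\end{itemize}

\begin{lemma}\label{L:equi}
If two sequences of data at a fixed scale $r_0$ have the same limit, then the difference between their values under $\Lambda^n_{r_0}$ tends to zero.
\end{lemma}

\begin{proof}
We take $r_0=1$, as the other cases are the same. If $y=+\infty$, both values tend to zero by Lemma \ref{L:surgery}(a). So assume $y<\infty$.

Run both data with the same weights and the same increments of $S$ on $[0,1]$. Couple all $n$ so that these converge almost surely to $\cL^0$ and a Brownian motion. Fix a small $r$ and use \eqref{E:tower}. The two profiles $f_{n,r},f'_{n,r}$ converge locally uniformly to one limit $f_r$. Let $\mathcal C_b$ be the event of Proposition \ref{P:coal} for this evolution, and let
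\[
\mathcal R=\Big\{\max_{[0,1]}(f_r+S)\le(f_r+S)(0)+b^{1/2}\Big\}.
\]
In units of $r$, the height $b^{1/2}$ equals $K^{1/2}$. By Lemma \ref{L:sandwich}, in these units $\sup_x(f_r(x)-x/2)\le f_r(0)+H$ outside a negligible event. So Lemma \ref{L:surgery}(a) shows that $\mathcal R^c$ makes a negligible contribution. By Proposition \ref{P:coal}, \eqref{E:growth} and H\"older's inequality, $\mathcal R\setminus\mathcal C_b$ contributes at most $Cr^{-1.3}b^{1.4}\le Cr^{0.08}$.

We claim that on $\mathcal C_b$, with probability tending to one, $f_{n,r}-f'_{n,r}$ is exactly constant on $[0,b]$. Fix one of the finitely many times $s$ in the definition of $\mathcal C_b$, and suppose the limiting geodesics all pass through $z>0$ at time $s$. The lattice geodesics from either datum to $[0,b]$ then converge to $z$ at time $s$.

Fix a compact interval $J\subset(0,\infty)$. During a short time before $s$, geodesics ending in $J$ avoid the boundary with probability close to one. On that event both profiles at time $s$ agree on $J$ with full-space evolutions. By Lemma \ref{L:sandwich}, with probability close to one, their increments on $J$ lie between those of a single lattice queueing pair. For the future of time $s$ we use a pair for the limit $\cL^0$. The proof of Lemma \ref{L:count} applies to these two pairs, with an error that vanishes as $n\to\infty$. So for small $\epsilon$, with probability close to one, the lattice walks have equal increments on each interval $[i\epsilon,(i+2)\epsilon]\cap J$ containing $z$. The two profiles at time $s$ then differ by a constant near $z$. All the geodesics pass there, so $f_{n,r}$ and $f'_{n,r}$ differ by the same constant on $[0,b]$. Letting $J$ grow proves the claim.

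It remains to treat the event that this difference is constant. Apply Lemma \ref{L:surgery}(b) to both data, with the same weights for $\bar h$. They select the same $\xi$. The profiles $f^\xi$ and $S^\xi$ agree up to additive constants that tend to zero, and the difference of the two thresholds $Y$ also tends to zero. We can absorb all three differences into the increment of $S$ over $[\xi,\xi+r]$. This increment is not used in the choice of $\xi$, and it enters $(f^\xi,Y,S^\xi)$ only as an additive constant in $S^\xi$. It is a centered sum of $r\ell_n$ exponential variables, so shifting it by $o(1)$ changes its law by $o(1)$ in total variation.

Thus the upper limit of the difference is at most $Cr^{0.08}$. Let $r\to0$.
\end{proof}

The data form a countable union of compact sets. By Lemma \ref{L:equi} and the Arzel\`a--Ascoli argument, we may pass to a subsequence along which each $\Lambda_r^n$ converges, along convergent data, to a continuous function $\Lambda_r^*$. The limits satisfy \eqref{E:growth} and Lemma \ref{L:surgery}. They also satisfy \eqref{E:tower}, with $f$ evolving under $\cL^0$ and $S$ extended by Brownian motion. Write $T_r^*$ for the limit of $T_{r\ell_n}$.

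\subsection{The limit is determined by one number}

\begin{lemma}\label{L:liouville}
We have $T^*_{1/4}=2T^*_1$. If $T_1^*=0$, then for every $r_0\le1$ the function $\Lambda^*_{r_0}$ vanishes on all data with compactly supported $f$.
\end{lemma}

\begin{pro}
\end{pro}
\begin{proof}
\textbf{Step 1: Brownian data.} Let $r$ be small and $r^{0.98}\le v\le1$. Let $f$ be a Brownian profile at time $-r^{3/2}$, and let $S$ be Brownian on $[0,v]$. By Lemma \ref{L:surgery}(b), we may replace $\Lambda_r^*(f,y,S)$ by $\Lambda_r^*(f^\xi,Y,S^\xi)$. With $\bar h$ as in that lemma, put
\[
U(x)=\Big(y\vee\sup_{[x,\infty)}(\bar h+S)\Big)-(\bar h+S)(x).
\]
Then $\Lambda_r^*(f^\xi,Y,S^\xi)$ is a function of $U(2b)$ and of the \emph{inner variables}. These are $f-\bar h(2b)$ on $[0,b]$ and the increments of $\bar h$ and $S$ on $[0,2b]$. Let $\chi_r(u)$ be the average of this function over the inner variables, with $U(2b)$ set equal to $u$. We have $|\chi_r|\le Cr^{-1.3}$. By Lemma \ref{L:surgery}(a), $\chi_r(u)$ is negligible for $u\ge r^{0.49}$. Define
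\[
c_r=\int_0^{r^{0.49}}\chi_r(u)\,du .
\]
This number does not depend on $v$, on $y$, or on $S$ beyond $v$.

By Lemma \ref{L:burke}, $\bar h$ is Brownian and $-f=\cL'\diamond(-\bar h)$ for an independent slab of duration $r^{3/2}$. Outside a negligible event, $f|_{[0,b]}$ is determined by $\bar h$ and $\cL'$ at depths below $2b$. Likewise $f|_{[v,\infty)}$ is determined by them at depths above $v/2$. Up to a negligible error, the following three families are therefore independent:
\begin{itemize}[nosep]
\item the inner variables;
\item the increments of $\bar h+S$ on $[2b,v/2]$;
\item $U(v/2)$, together with the $\sigma$-algebra $\mathcal F_v$ of $f$ and $S$ on $[v,\infty)$.
\end{itemize}
As $x$ decreases from $v/2$ to $2b$, the process $U(x)$ is a reflected Brownian motion. Write $p_v$ for the Gaussian density of the increment of $\bar h+S$ over this interval. Given $U(v/2)=u'$, the density of $U(2b)$ at $u\le r^{0.49}\le v^{1/2}$ is
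\[
p_v(u'-u)+p_v(u'+u)=2p_v(u')+O\big(u^2v^{-3/2}e^{-c(u')^2/v}\big).
\]
There is no term linear in $u$. Integrate against $\chi_r$, and use $r^{-1.3}r^{1.47}=r^{0.17}$. Up to an error that is negligible in $L^1$, uniformly in the additive constant of $f$,
\begin{equation}\label{E:expansion}
\E[\Lambda_r^*\mid\mathcal F_v]=\E\Big[2c_r\,p_v(U(v/2))+O\big(r^{0.17}v^{-3/2}e^{-cU(v/2)^2/v}\big)\Bigm|\mathcal F_v\Big].
\end{equation}

\textbf{Step 2: the reference test.} Use \eqref{E:tower}, stationarity, and \eqref{E:expansion} with $v=1$. As $r\to0$ we get
\[
T_1^*=c_r(A+o(1))+o(1)
\]
for an absolute constant $A>0$. By Brownian scaling, the same computation with $v=1/4$ gives $T^*_{1/4}=c_r(2A+o(1))+o(1)$. This proves the first claim. It also shows that $T_1^*=0$ implies $c_r\to0$.

\textbf{Step 3: general data.} Assume $c_r\to0$. Again we take $r_0=1$. Fix a finite $y$, and fix $S$ on $[1,\infty)$. Let $\mathsf W$ be Wiener measure with a Lebesgue additive constant. Let $\Phi$ be a Lipschitz function of the restriction of $f$ to a compact interval, with bounded support. By \eqref{E:tower} and Lemma \ref{L:burke},
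\begin{equation}\label{E:test}
\int\Phi(f)\Lambda_1^*(f,y,S)\,\mathsf W(df)=\int\Phi_*(f)\,\E\Lambda_r^*(f,y,S)\,\mathsf W(df),
\end{equation}
with $\Phi_*$ as in Lemma \ref{L:influence}. Let $v_*$ be the least dyadic number above $r^{0.98}$, and write
\[
\Phi_*=\Phi_1+\sum_{v_*\le v<1}(\Phi_v-\Phi_{2v})+(\Phi_*-\Phi_{v_*}),
\]
where $v$ is dyadic. By \eqref{E:expansion}, the first term contributes $O(|c_r|+r^{0.17})$.

The term indexed by $v$ is $\mathcal F_v$-measurable, so \eqref{E:expansion} applies. Outside a negligible event, $|\bar h-f|\le r^{0.49}$ on $[0,1]$. Thus $e^{-cU(v/2)^2/v}$ is negligible in $v$ unless $f+S$ stays below its value at $2v$ plus $v^{0.49}$ on $[2v,1]$. This last event is decreasing in the increments of $f$, and has probability at most $Cv^{0.49}$. After integration over the additive constant, $|\Phi_v-\Phi_{2v}|$ is bounded by the increasing function $q_{2v}$ of Lemma \ref{L:influence}, up to negligible errors. By Harris's inequality, the term contributes at most
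\[
Cv^{1.4}\big(|c_r|v^{-1/2}+r^{0.17}v^{-3/2}\big).
\]
The sum over $v$ is $O(|c_r|+r^{0.07})$.

For the last term use \eqref{E:growth}, Lemma \ref{L:surgery}(a), and Harris's inequality in the same way. It contributes at most $Cr^{-1.3}v_*^{1.4}=O(r^{0.07})$.

Letting $r\to0$, we find that \eqref{E:test} vanishes for every $\Phi$. Wiener measure has full support. So we can choose probability densities $\Phi$ under which $f$ converges, in the sense above, to any given compactly supported profile. Continuity of $\Lambda^*_1$ completes the proof, including the cases $y=\pm\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
If the second inequality failed for some $\eta$ and arbitrarily small $\delta$, we would obtain a limit with $T^*_{1/4}\ne2T^*_1$. This contradicts Lemma \ref{L:liouville}.

If the first failed for all choices of $C_*$ and $\delta$, there would be a normalized sequence with $m(\ell_n)>n|T_{\ell_n}|+1/2$. Then $T^*_1=0$. Choose data with $|\Lambda_1^n|\ge D_1^{200}/2$. By \eqref{E:tower}, \eqref{E:D} and \eqref{E:growth},
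\[
|\Lambda_1^n|\le Cr^{-1.3}\big(1+r^2D_1^{200}\big).
\]
Taking $r$ small shows that $D_1$ is bounded along the sequence. We may therefore apply \eqref{E:tower} and Lemma \ref{L:surgery}(b), and get
\[
\Lambda_1^n=\E\Lambda_r^n(f^\xi,Y,S^\xi)+O(r).
\]
If $f^\xi\equiv-\infty$, the integrand is zero. Otherwise subtract constants so that $\max f^\xi=0$ and $S^\xi(\xi)=0$, and adjust $Y$ accordingly. For fixed $r$ these data are tight, and $f^\xi$ is supported in $[0,b]$. By Lemma \ref{L:liouville} the expectation tends to zero. For small $r$ this contradicts $|\Lambda^n_1|\ge1/2$.
\end{proof}

\section{The critical point and its window}\label{S:tuning}

We now take the boundary law $\mu_a$ and iterate Proposition \ref{P:main}. Fix $\eta$ with $4C_*\eta\le10^{-3}$, and fix the corresponding $\delta\le1/100$.

Call a scale \emph{very good} if it is $\delta/2$-good and tameness holds with $1/5$ in place of $1/4$. Fix $\ell_0$ such that every scale $\ell\ge\ell_0$ is very good for the boundary law $\Exp(a)$, whenever $a$ and $\alpha$ are within $\ell^{-0.51}$ of $1/2$. We say that $(a,\alpha)$ \emph{survives to $L$} if all scales in $[\ell_0,L]$ are $\delta$-good.

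We use the two functions
\[
\psi(z)=\int(x-z)_+\,\mu_a(dx)-\alpha^{-1}e^{-\alpha z},\qquad\psi_0(z)=e^{-z}.
\]
The first is the cost of exchanging a $\mu_a$ weight for an $\Exp(\alpha)$ weight. Indicating the function in the notation, put
\[
\kappa_\ell(a,\alpha)=T_\ell(\psi)/T_\ell(\psi_0).
\]
At a fixed scale, these quantities, their derivatives in $(a,\alpha)$, and the law of $X^\ell$ are continuous under weak convergence of $\mu$. This uses the exponential moment bound.

\subsection{Iteration over scales}

\begin{lemma}\label{L:iterate}
Let $\epsilon_0$ be small, and let $(a,\alpha)$ lie in a small fixed neighborhood of $(1/2,1/2)$. If $(a,\alpha)$ survives to $L$, then for all $\ell\le L$,
\begin{gather}
c\,\ell^{-0.501}\le T_\ell(\psi_0)\le m_{\psi_0}(\ell)\le C\ell^{-0.499},\label{E:ref}\\
|\kappa_\ell-\kappa_L|\le C\ell^{-0.79},\qquad m_\psi(\ell)\le C\ell^{-1.3}+C|\kappa_L|\ell^{-0.499}.\label{E:kappa}
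\end{gather}
\end{lemma}

\begin{proof}
For any nonzero function $\phi$ in place of $\psi$, put $u_\ell=\ell^{1/2}T_\ell$ and $N_\ell=\ell^{1/2}M(\ell)>0$. Proposition \ref{P:main} gives
\[
N_\ell\le\max\big(4^{-0.8}N_{\ell/4},\,2C_*|u_\ell|\big),\qquad|u_\ell-u_{\ell/4}|\le\eta N_\ell .
\]
Consider the condition $N_\ell\le2C_*|u_\ell|$. If it holds at $\ell/4$, then $|u_\ell/u_{\ell/4}-1|\le10^{-3}$, and it holds at $\ell$ as well. Until it first holds, $N_\ell\le C\|\phi\|\ell^{-0.8}$. In particular,
\begin{equation}\label{E:stable}
T_L(\phi)=0\quad\Longrightarrow\quad m_\phi(\ell)\le C\|\phi\|\ell^{-1.3}\ \text{ for all }\ell\le L.
\end{equation}

Take $\phi=\psi_0$. In the exact critical model, $h+S$ is a centered random walk after its first step, so $u_\ell\ge c$ at all scales. By continuity, nearby models satisfy $u_\ell\ge c/2$ at any fixed large scale. Since $u_\ell\le N_\ell$, the condition must hold by that scale. This proves \eqref{E:ref}.

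Now apply \eqref{E:stable} to $\phi=\psi-\kappa_L\psi_0$, and divide by $T_\ell(\psi_0)$. We get $|\kappa_\ell-\kappa_L|\le C(1+|\kappa_L|)\ell^{-0.79}$. Taking a fixed large $\ell$ bounds $\kappa_L$, and \eqref{E:kappa} follows.
\end{proof}

\subsection{The exchange}

\begin{prop}\label{P:exchange}
Consider a sequence of models as in Lemma \ref{L:iterate} that survive to $L\to\infty$. Suppose that $|\kappa_L|\le L^{-0.51}$ and that $(1/2-\alpha)L^{1/2}$ converges. Then $X^L$ has the same limit $\cL^\rho$ as the exact model with parameter $\alpha$.
\end{prop}

\begin{proof}
By Lemma \ref{L:tails} we may assume that $X^L$ converges to some $\mathcal M$. The limit has independent increments and satisfies the reverse triangle inequality. By the characterization theorem, it suffices to identify the law of $f\diamond\mathcal M_{0,t}$ for finitely supported $f$.

\textbf{Step 1: a random walk at the final time.} Let $S'$ be a walk with increments $\Exp(1-\alpha)-2$ and $S'(0)=0$. Let $\Phi$ be as in Lemma \ref{L:influence}, in units of $L$. We show that, in these units,
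\[
\E[\Phi(S')\,f\diamond X_{0,t}\diamond S']
\]
changes by $o(1)$ when the boundary weights are exchanged for $\Exp(\alpha)$ weights, from last to first. By the bound on $\Gamma$, the columns within time $\theta$ of either end cost $O(\theta^{1/3})$ in total. There are $O(L^{3/2})$ other columns. It suffices to show that each costs $o(1/L)$ in lattice units.

When such a column is exchanged, the profile $S$ coming from the future is a stationary walk, independent of the past. The cost is $\E[\Phi_*\psi(Z)]$, with $y=-\infty$. Take scales $\ell_-\asymp L^{\vartheta/10}$ and $\ell_+\asymp L$, with $\ell_+\le\theta^{2/3}L$, and write
\[
\Phi_*=\Phi_{\ell_+/L}+\sum_{\ell_-\le\ell<\ell_+}\big(\Phi_{\ell/L}-\Phi_{4\ell/L}\big)+\big(\Phi_*-\Phi_{\ell_-/L}\big).
\]
By \eqref{E:kappa}, $m_\psi(\ell)\le C\ell^{-1.005}$. For a term that depends only on $S|_{[\ell,\infty)}$, condition on this restriction and on the profile $\ell^{3/2}$ columns earlier. The conditional mean of $\psi(Z)$ is at most $m_\psi(\ell)D_\ell^{200}$. So the first term contributes $O(L^{-1.005})$. By Lemma \ref{L:influence} and H\"older's inequality, the sum contributes at most
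\[
C\sum_{\ell_-\le\ell<\ell_+}\ell^{-1.005}(\ell/L)^{1-\varsigma}=o(1/L),
\]
if $\varsigma$ is small enough.

For the last term, use $|\psi(Z)|\le Ce^{-\vartheta Z/2}$, which is decreasing in the increments of $S$. By \eqref{E:ref} and Jensen's inequality, its mean is at most $CL^{-\vartheta/5}$. Harris's inequality bounds the contribution by $C(\ell_-/L)^{1-\varsigma}L^{-\vartheta/5}=o(1/L)$.

\textbf{Step 2: from means to laws.} Choose probability densities $\Phi$ that concentrate the limit of $S'$ near a given finitely supported profile $f'$, up to an additive constant. Step 1 then gives
\[
\E[f\diamond\mathcal M_{0,t}\diamond f']=\E[f\diamond\cL^\rho_{0,t}\diamond f'].
\]
Let $V$ denote the variable on either side. Add a point $x$ to both supports, with $f(x)=u$ and $f'(x)=0$, and let $x\to\infty$. The passage time from $(x,0)$ to $(x,t)$ converges to a rescaled GUE Tracy--Widom variable $\zeta$, independent of $V$. By \eqref{E:box}, paths between $x$ and the old supports do not contribute.

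Hence $\E\max(V,u+\zeta)$ is the same for both models, for every $u$. This determines the law of $V-\zeta$. The characteristic function of $\zeta$ is analytic, so its zeros are isolated, and the law of $V$ is determined. Finally, as $f'$ varies, $\P(V\le0)$ gives all finite-dimensional distributions of $f\diamond\mathcal M_{0,t}$.
\end{proof}

\begin{corollary}\label{C:continue}
There are $\delta'>0$ and $L_1$ with the following property. If $(a,\alpha)$ survives to $L\ge L_1$, and
\[
|\kappa_L|\le L^{-0.51},\qquad|\alpha-1/2|\le\delta'L^{-1/2},
\]
then it survives to $4L$. If $L$ is very good, so is $4L$.
\end{corollary}

\begin{proof}
A sequence of counterexamples with $\delta'\to0$ and $L\to\infty$ would converge to $\cL^0$, by Proposition \ref{P:exchange}. Since $\cL^0$ is scale invariant, so would $X^{4L}$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T:main}]
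Choose scales $L_1\ll L_2\ll L_3$, and then choose $\epsilon_0$ small in terms of $L_3$.

\textbf{Step 1: the critical point.} Set $\alpha=1/2$. For $\mu=\Exp(1/2)$ we have $\psi(z)=e^{-az}/a-2e^{-z/2}$. This has the sign of $1/2-a$, and its size is at least $3|a-1/2|\psi_0(z)$ for $a$ near $1/2$.

By continuity, the following holds for our $\mu$. For $|a-1/2|\le L_3^{-0.51}$, all scales in $[\ell_0,L_3]$ are very good. On some closed subinterval, $\kappa_{L_3}$ has range exactly $[-L_3^{-0.51},L_3^{-0.51}]$. Suppose we have such an interval at scale $L$. By Corollary \ref{C:continue}, all its points survive to $4L$, and $|\kappa_{4L}-\kappa_L|\le CL^{-0.79}$. By the intermediate value theorem it contains such an interval at scale $4L$.

Let $a_c$ lie in all these intervals, and put $P_c=(a_c,1/2)$. Every scale above $\ell_0$ is very good at $P_c$. Letting $L\to\infty$ in \eqref{E:kappa} gives $|\kappa_\ell(P_c)|\le C\ell^{-0.79}$.

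\textbf{Step 2: derivatives.} For $\ell\ge L_2$, let $B_\ell$ be the ball of radius $\ell^{-0.76}$ around $P_c$. As the parameter varies in $B_\ell$, the joint law of $\ell^{1.51}$ boundary weights changes by $o(1)$ in total variation. So every point of $B_\ell$ survives to $4\ell$. There, $e_\ell=\kappa_{4\ell}-\kappa_\ell$ is $O(\ell^{-0.79})$.

The parameters enter $T_\ell$ through $\psi$ and through exponential tilts of $O(\ell^{3/2})$ independent variables. The $j$th derivatives of the likelihood ratio therefore have $L^p$ norm $O(\ell^{0.75j})$ for every $p$. By H\"older's inequality and \eqref{E:ref},
\[
|\nabla^jT_\ell(\psi_0)|\le C_j\ell^{0.755j}\,T_\ell(\psi_0),\qquad\text{and hence}\qquad|\nabla^je_\ell|\le C_j\ell^{1+0.755j}.
\]
Interpolate between this bound, for a large $j$, and the bound on $e_\ell$ itself. On $B_\ell$ we obtain
\[
|\nabla e_\ell|\le C\ell^{-0.03},\qquad|\nabla^2e_\ell|\le C\ell^{0.73}.
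\]
Consequently $\nabla\kappa_\ell(P_c)=\mathbf v+O(\ell^{-0.03})$ for some $\mathbf v\in\R^2$, and $|\nabla^2\kappa_\ell|\le C\ell^{0.73}$ on $B_\ell$.

For $\mu=\Exp(1/2)$, the function $\psi$ vanishes when $a=\alpha$. So in that case $\nabla\kappa_{L_2}(1/2,1/2)=(-s,s)$, where
\[
s=T_{L_2}\big((4+2z)e^{-z/2}\big)/T_{L_2}(\psi_0)\ge4.
\]
By our choice of $L_2$, $L_3$ and $\epsilon_0$, the vector $\mathbf v$ is within distance $1$ of $(-s,s)$. Hence there is $\sigma>0$ with $\mathbf v\cdot(\sigma,1)=0$.

\textbf{Step 3: the window.} Let $(a,\alpha)=P_c+x(\sigma,1)$ with $x\neq0$ small, and take a scale $\ell\asymp|x|^{-1.3}$. Then $(a,\alpha)\in B_\ell$, and Taylor's formula gives
\[
|\kappa_\ell(a,\alpha)|\le C\big(\ell^{-0.79}+|x|\ell^{-0.03}+x^2\ell^{0.73}\big)\le C|x|^{1.027}.
\]
By \eqref{E:kappa}, the same bound holds for $\kappa_L$ at every larger scale $L$ to which the pair survives. It is below $L^{-0.51}$ as long as $L\le x^{-2}$. By Corollary \ref{C:continue}, the pair thus survives to a scale $L\asymp x^{-2}$ with $|\kappa_L|\le L^{-0.51}$.

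For $\rho\ne0$, take $x=-2^{-4/3}\rho n^{-1/3}$, so that $L\asymp n^{2/3}$. For $\rho=0$, use $P_c$ and any scale $L\asymp n^{2/3}$. Along any subsequence on which $Ln^{-2/3}$ converges, Proposition \ref{P:exchange} gives $\cL_n\to\cL^\rho$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:kardar}]
The GOE limit follows from Theorem \ref{T:main} with $\rho=0$, since it holds for the exact critical model \cite{BBCS}.

In lattice units, superadditivity of $X$, subadditivity of $\Gamma$, and \eqref{E:gain} give
\begin{equation}\label{E:constant}
\E X(0,0;0,t)\le t\,(g(a)-4)\le\E\Gamma[0,t]\le\E X(0,0;0,t)+Ct^{1/3}.
\end{equation}
Here $C$ does not depend on the boundary law. At $a_c$ the mean is $O(t^{1/3})$, by Lemma \ref{L:tails}. So $g(a_c)=4$, and by monotonicity $g(a)=4$ for $a\ge a_c$.

Now fix $\rho>0$. For $x\downarrow0$, let $a=a_c-\sigma x$ and $t=\rho^3/(16x^3)$. Compare with the exact model with parameter $1/2-x$. By Theorem \ref{T:main} and the moment bounds of Lemma \ref{L:tails}, the two means of $X(0,0;0,t)$ differ by $o(t^{1/3})$. The exact model also satisfies \eqref{E:constant}, and its time constant is $(1/4-x^2)^{-1}=4+16x^2+O(x^4)$. Hence
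\[
\limsup_{x\downarrow0}\,x^{-2}\,\big|g(a_c-\sigma x)-4-16x^2\big|\le C\rho^{-2}.
\]
Let $\rho\to\infty$.
\end{proof}

\section{Open problems}\label{S:open}

Closeness to the exponential law was used only to start the induction. To remove it, one would have to rule out other critical scaling limits.

\begin{prob}
Prove Theorem \ref{T:main} for every boundary law with an exponential moment whose tilts pass through the transition. Prove the analogous statement for a constant boundary weight, with that weight as the parameter.
\end{prob}

Continuity of the limit requires the largest of $n$ boundary weights to be $o(n^{1/3})$.

\begin{prob}
Suppose the boundary strength is varied by adding a constant to the weights. Is the tail condition $\mu([x,\infty))=o(x^{-3})$ sufficient for convergence to $\cL^\rho$?
\end{prob}

\end{document}
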